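\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\d}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bY}{\mathbf Y}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Metastability and equalization of roll wave trains in the inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

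\begin{document}

\begin{abstract}
The inviscid Saint-Venant equations admit a continuum of irregular roll wave trains, in which each roll has its own length. We determine their nonlinear evolution under a small viscosity $\nu$, on a periodic domain. We assume that each roll, repeated periodically, is spectrally stable for the inviscid equations. We prove that the train stays frozen for a time $e^{S/\nu}$, with $S$ explicit, and then moves by a nearest-neighbor law which we derive. This law has a maximum principle. As a result the train does not coarsen: its rolls equalize, and the solution converges to an exactly periodic viscous wave. The admissible initial disorder in the wavelengths is independent of $\nu$. The proof rests on resolvent bounds, with a spectral gap uniform in $\nu$, for trains with several shocks and sonic points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

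We study the long-time dynamics, for small viscosity $\nu>0$, of roll waves of the Saint-Venant equations
\[
h_t+(hu)_x=0,\qquad (hu)_t+\Big(hu^2+\frac{h^2}{2F^2}\Big)_x=h-|u|u+\nu(hu_x)_x .
\]
Here $h$ is the height of a fluid layer on an incline, $u$ is its velocity, and $F>2$ is the Froude number. In the mass coordinate $y$, with $\tau=1/h$, the system for $W=(\tau,u)$ reads
\be\label{sv}
\tau_t-u_y=0,\qquad u_t+\Big(\frac{\tau^{-2}}{2F^2}\Big)_y=1-\tau|u|u+\nu(\tau^{-2}u_y)_y .
\ee

Periodic roll waves are fairly well understood in each model separately. For $\nu=0$ they were found by Dressler \cite{D}. Building on \cite{N}, Johnson, Noble, Rodrigues, Yang and Zumbrun \cite{JNRYZ} reduced their spectral stability to a periodic Evans--Lopatinsky determinant $\Delta(\lambda,\xi)$ and computed the stability diagram. Linear damping estimates were obtained in \cite{RZ2}. For fixed $\nu>0$, diffusive spectral stability implies nonlinear stability \cite{JZN,RZ1}, and the spectral conditions are studied in \cite{BJNRZ}.

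The passage between the two models is singled out in \cite[\S1.3]{JNRYZ} as the main open problem of the subject. H\"arterich \cite{H} showed that Dressler profiles are limits of viscous ones. Le Blanc \cite{L} showed that inviscid solutions near roll waves persist under artificial viscosity on bounded time intervals. On long time scales the two models must differ. Inviscid rolls of unequal lengths can be concatenated into exact traveling waves, and these irregular trains do not persist as viscous traveling waves. By analogy with phase transitions, it is suggested in \cite[\S2.1]{JNRYZ} that their rolls interact slowly and may eventually coarsen. Formal and numerical studies of roll interaction appear in \cite{BM}.

Our goal is to determine what happens to such trains. They lie at distance of order one from every periodic wave, so the local theory at fixed $\nu$ does not apply to them.

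\subsection{Rolls, trains, and the stability hypothesis}

A traveling wave of \eqref{sv} depending on $y-st$, $s>0$, has the form $(\tau,u)=(T,U)$ with $T=1/H$ and $U=c-sT$. The constant $c$ is its Eulerian speed. When $U>0$ the profile solves
\be\label{prof}
\nu sH'=P(H)-M,\quad M'=g(H,c),\qquad P=\frac{s^2}{H}+\frac{H^2}{2F^2},\quad g=1-TU^2 .
\ee
Let $\nu=0$. Smooth passage through the sonic height $H_s=(Fs)^{2/3}$, where $P'=0$, forces
\[
c=c_0(s):=(1+1/F)H_s^{1/2},\qquad H'=v_0(H):=g(H,c_0)/P'(H).
\]
A \emph{roll} rises from $H_s$ to a height $H_+$, drops through a shock to the height $H_-$ with $P(H_-)=P(H_+)$, and rises again to $H_s$. Its mass and length are
\[
Y=\int_{H_-}^{H_+}\frac{dH}{v_0},\qquad X=\int_{H_-}^{H_+}\frac{dH}{Hv_0}.
\]
Each $(s,Y)\in(0,\infty)^2$ determines one roll, so $X=X(s,Y)$. Repeating a roll gives a Dressler wave. Any rolls with the same $s$ can be concatenated.

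\begin{definition}\label{d:stable}
A roll is \emph{stable} if, for the corresponding Dressler wave, $\lambda^{-1}\Delta(\lambda,\xi)$ has no zero with $\Re\lambda\ge0$, $|\xi|\le\pi/X$, other than $(\lambda,\xi)=(0,0)$.
\end{definition}

This is a purely inviscid condition. According to the computations of \cite{JNRYZ}, it holds inside a lens-shaped region of parameters, present for $2<F\lessapprox16.3$. We take it as a hypothesis, and fix $F$ and an open set $\cU$ of stable rolls $(s,Y)$.

In Section~\ref{s:profiles} we attach to each roll a $Y$-periodic viscous profile $H^\nu(y;s,Y)$, which crosses $H_s$ upward at $y=0$. Its speed $c_\nu(s,Y)$ depends on $Y$ only at exponentially small order:
\be\label{cY}
\d_Yc_\nu=\exp\Big(-\frac{S(s,Y)+o(1)}{\nu}\Big),\qquad S(s,Y):=\frac1s\int_{H_s}^{H_+}\frac{P'(H)^2}{g(H,c_0)}\,dH .
\ee

Fix $N\ge2$ and a total mass $\cY$, and pose \eqref{sv} on $\R/\cY\Z$. A \emph{train} is a point $p=(s,y_1,\dots,y_N)$ with $y_1<\dots<y_{N+1}:=y_1+\cY$. We set
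\[
Y_j=y_{j+1}-y_j,\quad X_j=X(s,Y_j),\quad c_j=c_\nu(s,Y_j),\quad \omega(p)=\max_jc_j-\min_jc_j ,
\]
with indices taken modulo $N$. We write $W_p$ for the function obtained by placing the viscous roll $(s,Y_j)$ on $[y_j,y_{j+1}]$ and smoothing at the junctions; see \S\ref{s:glue}. Let $\cP$ be the set of trains with all rolls in $\cU$. Compactness in $\cP$ is understood modulo translation.

\subsection{Main results}

Our first theorem reduces \eqref{sv} to a system of ordinary differential equations.

\begin{theorem}[Law of motion]\label{t:law}
Let $\cK\subset\cP$ be compact, and let $\cK'\subset\cP$ be a compact neighborhood of $\cK$. There are positive constants $\nu_0,\theta,C$ and $K_0>K$ with the following property. Let $\nu<\nu_0$, $p^0\in\cK$, and
\[
\delta:=\|W(0)-W_{p^0}\|_{H^1}\le\nu^{K_0}.
\]
Then there is a Lipschitz curve $p(t)$, with $|p(0)-p^0|\le\nu^{-K}\delta$, such that the solution $W$ of \eqref{sv} exists as long as $p$ stays in $\cK'$. On that time interval, with $b(t)=\omega(p(t))+\delta e^{-\theta t}$,
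\be\label{close}
\|W(t)-W_{p(t)}\|_{H^1}+|\dot y_j-s|\le\nu^{-K}b(t),\qquad |\dot s|+|\dot Y_j|\le Cb(t),
\ee
and
\be\label{law}
\dot X_j-c_0'(s)\,\dot Y_j=c_{j+1}-c_j+o(1)\,b(t),\qquad j=1,\dots,N .
\ee
The $o(1)$ tends to zero with $\nu$, uniformly in time and in the data.
\end{theorem}

The rolls need not be close to each other in size. Together with $\sum_jY_j=\cY$, the equations \eqref{law} determine $\dot s$ and the $\dot Y_j$.

The left side of \eqref{law} comes from the inviscid Whitham system. With the roll index $j$ as a continuous variable, that system reads $\d_tY=\d_js$, $\d_tX=\d_jc_0(s)$. It has a stationary Riemann invariant $\cI(s,Y)$, defined by
\be\label{RI}
d\cI=\kappa\,\big(dX-c_0'(s)\,dY\big),\qquad\kappa>0 .
\ee
We shall see that $X_Y>c_0'(s)$ for stable rolls. Hence $\cI$ exists near every stable roll and increases with $Y$. In the variables $\cI_j=\cI(s,Y_j)$, the law \eqref{law} is a monotone upwind scheme. This leads to a global result.

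\begin{theorem}[Equalization]\label{t:eq}
Let $\cI$ be a smooth solution of \eqref{RI} on $\cU$, and let $p^0\in\cP$. Suppose that the set
\[
\cK=\Big\{p\in\cP:\ \sum_jX_j=\sum_jX_j^0,\quad \min_k\cI_k^0\le\cI_j\le\max_k\cI_k^0\ \text{ for all } j\Big\}
\]
is compact. Then the following hold for $\nu$ small and $\|W(0)-W_{p^0}\|_{H^1}\le\nu^{K_0}$.
\begin{enumerate}
\item[(i)] The solution is global, and $p(t)$ stays within $o(1)$ of $\cK$ for all $t\ge0$.
\item[(ii)] There is a viscous traveling wave $W_\infty$, of period $\cY/N$ and speed $s_\infty$, such that
\[
\|W(t)-W_\infty(\cdot-s_\infty t)\|_{H^1}\le C_\nu\exp\big(-t\,e^{-C/\nu}\big).
\]
\item[(iii)] Suppose the $Y_j^0$ are not all equal. Let $t_\eps$ be the first time at which $(s,Y_1,\dots,Y_N)$ has moved by $\eps$. Then
\[
\lim_{\eps\to0}\ \limsup_{\nu\to0}\ \Big|\nu\log t_\eps-\min_jS(s^0,Y_j^0)\Big|=0 .
\]
\end{enumerate}
\end{theorem}

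The hypothesis asks that the region allowed by the maximum principle stay inside the stable set. It always holds near a stable periodic wave.

\begin{corollary}\label{c:eq}
Let $(s_*,Y_*)\in\cU$ and $\cY=NY_*$. There is $\eps>0$, independent of $\nu$, such that (i)--(iii) hold for every train with $|s^0-s_*|+\max_j|Y_j^0-Y_*|<\eps$.
\end{corollary}

Thus \emph{in the stable regime viscosity does not coarsen a roll wave train; it makes the train periodic}. On the way we obtain a factorization for the inviscid multi-shock stability problem, also raised in \cite{JNRYZ}. It shows that any train of stable rolls is spectrally stable (Proposition~\ref{p:inv}).

\subsection{Discussion and open problems}

The scheme of an approximately invariant manifold carrying exponentially slow motion goes back to Carr and Pego \cite{CP} and Fusco and Hale \cite{FH}, for the Allen--Cahn equation. There the layers attract and annihilate. The present problem is quasilinear, not self-adjoint and only partially parabolic. Moreover the layers are separated by sonic points rather than by stable equilibria.

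The viscous rolls are canard cycles in the sense of \cite{KS}. We construct them again because we need estimates on their dependence on parameters. The splitting of the spectral problem by the size of $\nu\lambda$ is in the spirit of Zumbrun's study of detonations \cite{Z}. The use of $H^1$ rather than $L^2$ at sonic points comes from \cite{JNRYZ}; see also \cite{RZ2}.

Our results have three limitations. The number of rolls is fixed, and the constants depend on it. Perturbations transverse to the manifold of trains must be polynomially small in $\nu$. Finally, we do not verify the inviscid hypothesis of Definition~\ref{d:stable}. Infinite trains, and the merging of rolls when $X_Y<c_0'$, are natural next problems.

\medskip
\noindent\emph{Notation.} Positive constants $C,K,\theta$ may change from line to line. They are independent of $\nu$. They, and all $o(1)$ terms, are uniform for parameters in compact sets. We write $[\phi]=\phi(H_+)-\phi(H_-)$, and $T_\pm,g_\pm$ for values at $H_\pm$.

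\section{Dressler's rolls and their viscous profiles}\label{s:profiles}

\subsection{Scale invariance and inviscid rolls}

Measure $(y,t,\tau,u)$ in the units $(H_s^2,H_s^{1/2},H_s^{-1},H_s^{1/2})$. This replaces $\nu$ by $\nu H_s^{-3/2}$ and gives $H_s=1$, $s=1/F$. We use this normalization in all computations made at a given $s$. Then, for $c=c_0$,
\[
P'=s^2(H-T^2),\qquad U=s(F+1-T),\qquad v_0=\frac{(F-T)^2-T}{H+1+T},
\]
\[
v_s:=v_0(1)=\frac{F(F-2)}3,\qquad T_*:=c_0'(s)=\frac{F+1}3=1+sv_s .
\]
Rolls exist for $1<T_-<T_{\rm hom}$, where $T_{\rm hom}<F$ is the smaller zero of $(F-T)^2-T$. On them $v_0>0$, $U>0$ and $g_-<0<g_+$. In terms of the shock level $M_0=P(H_\pm)$,
\be\label{XY}
\d_{M_0}Y=\frac1{g_+}-\frac1{g_-},\qquad \d_{M_0}X=\frac{T_+}{g_+}-\frac{T_-}{g_-},\qquad X_Y=\frac{g_+T_--g_-T_+}{[g]} .
\ee
Let $S_+=S$, and let $S_-$ be the analogous positive integral over $(H_-,1)$.

\begin{lemma}\label{l:signs}
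We have $S_->S_+$. If $X_Y>c_0'$, then $X_s<0$.
\end{lemma}

\begin{proof}
We have $sS_\pm=\int_{P(1)}^{M_0}dM/v_0(H_\pm(M))$. The jump condition reads $H_+H_-(H_++H_-)=2$, so $H_+H_-<1$. Hence $H+1+T$ is smaller at $H_+$ than at $H_-$, while $(F-T)^2-T$ is larger. So $v_0(H_+)>v_0(H_-)$, which gives the first claim.

Put $\bar T=X_Y>T_*>1$. By scaling, $X_s$ has the sign of $X-2\bar TY=\int(T-2\bar T)\,dy$. This is negative if $T_-\le2\bar T$. Otherwise let $k=|g_-|/(T_--2\bar T)$. As a function of $T$, $g$ decreases up to $T_*$ and then increases. We claim that $g\le k(2\bar T-T)$ on $[T_+,T_-]$.
\begin{itemize}
\item On $[2\bar T,T_-]$ this follows from $g\le g_-$.
\item On $[1,2\bar T]$ it follows from $g\le0$.
\item On $[T_+,1]$, \eqref{XY} gives $g\le g_+=|g_-|(\bar T-T_+)/(T_--\bar T)<k\bar T$.
\end{itemize}
Since $\int g\,dy=[P]=0$, integration yields $X<2\bar TY$.
\end{proof}

\subsection{Viscous rolls}

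We call an upward crossing of $H=1$ a \emph{sonic point} and a downward crossing a \emph{shock center}. A \emph{cell} is the interval between consecutive shock centers, and $d$ is the distance to the nearest shock center. Let $\bar H$ be the decreasing viscous shock, $s\bar H'=P(\bar H)-M_0$, $\bar H(0)=1$.

\begin{proposition}\label{p:prof}
For small $\nu$ there is a speed $c=c_0+O(\nu)$, smooth in $(M_0,\nu)$, for which the orbit of \eqref{prof} through $(H,M)(0)=(1,M_0)$ is periodic, with one sonic point $y_s$ per period. As $\nu\to0$, its period converges to the inviscid mass, $H$ converges to the Dressler profile in $C^5$ on compact subsets of the open cell, and $H(\nu\zeta)\to\bar H(\zeta)$ locally uniformly. Moreover
\be\label{slope}
|H'-v_0(H)|\le C\big(\nu+\nu^{-1}e^{-\theta d/\nu}\big).
\ee
\end{proposition}

\begin{proof}
On an interval slightly larger than $[H_-,H_+]$ we construct polynomials $v=v_0+\nu v_1+\cdots$ and $c^\sharp=c_0+O(\nu)$ in $\nu$ such that
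\[
r:=P'v-g(\cdot,c)-\nu s\,vv'=(2UT+o(1))(c-c^\sharp)+O(\nu^8).
\]
At each order the correction to $c^\sharp$ is chosen so that division by $P'$ is possible at $H=1$. Let $|c-c^\sharp|\le C_1\nu^8$. Along a solution, $w=H'-v(H)$ satisfies
\be\label{weq}
\nu sw'=\big(P'(H)-\nu sv'(H)\big)w+r(H).
\ee

Follow the orbit forward from $(1,M_0)$. On the scale $y=\nu\zeta$ it converges to $\bar H$. So at $y=\nu\zeta_0$, with $\zeta_0$ large and fixed, $H-H_-$ and $\nu w$ are small. While $H$ stays near $H_-$ we have $P'\le-\theta$, and \eqref{weq} gives
\[
|w|\le|w(\nu\zeta_0)|e^{-\theta(y-\nu\zeta_0)/\nu}+C\nu^8 .
\]
Therefore $H$ stays near $H_-$ for a time independent of $\nu$. After that $P'\le0$ as long as $H\le1$. So $w=O(\nu^7)$, and $H$ reaches $1$ transversally in bounded time.

If $c-c^\sharp=\pm C_1\nu^8$ with $C_1$ large, then $\pm r\ge\nu^8$. By Duhamel's formula in \eqref{weq}, $\pm w>0$ at the arrival point. The backward orbit passes near $H_+$ and arrives at $H=1$ with $\mp w>0$. For some intermediate $c$ the two slopes agree, and the orbit closes. The stated bounds follow from those on $w$, each derivative of $w$ costing a factor $\nu^{-1}$.

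It remains to prove smoothness. A variation $(h,m,f)$ of $(H,M,c)$ solves $\nu sh'=P'h-m$, $m'=g_Hh-2UTf$. With $J=H'm-gh$ we get
\be\label{mel}
(e^{-\Phi}J)'=-2UTH'e^{-\Phi}f,\qquad \Phi(y):=\int_{y_s}^y\frac{P'(H)}{\nu s}\ \ge0 .
\ee
By Laplace's method, $\mu:=\int_0^Y2UTH'e^{-\Phi}$ is positive and of exact order $\sqrt\nu$. At any closed orbit as above, \eqref{mel} shows that the $c$-derivative of the mismatch in $M$ between the two half-orbits is $-\mu/H'(y_s)<0$. So $c$ is unique in its window, and the implicit function theorem applies.
\end{proof}

We now undo the scaling and move the sonic point to $y=0$.

\begin{lemma}\label{l:dep}
On compact sets, for small $\nu$, these waves can be parametrized by $s$ and their period $Y$. The resulting $H^\nu(y;s,Y)$, $c_\nu(s,Y)$ and $X_\nu=\int_0^Ydy/H^\nu$ have the following properties.
\begin{enumerate}
\item[(a)] $X_\nu\to X$ in $C^1$.
\item[(b)] Each derivative of $H^\nu$ and $c_\nu$ is $O(\nu^{-K})$.
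\item[(c)] Formula \eqref{cY} holds.
\item[(d)] For some $\eta>0$, $|\d_y^k\d_YH^\nu|\le\nu^{-K}\d_Yc_\nu$ on $-\eta\le y\le\nu$. Also $\d_Yc_\nu$ and $\d_YH^\nu$ are $O(e^{-\theta/\nu})$ on $|y|\le\eta$, with all their derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with the parameters $(M_0,\nu)$ and the cell $[0,Y]$ of Proposition~\ref{p:prof}. In \S\ref{s:C1} we show, using only that proposition, that the $M_0$-derivatives of the viscous mass and length converge to \eqref{XY}, and that their $\nu\d_\nu$-derivatives tend to zero. By scaling, this justifies the parametrization and gives (a).

For (b), note that the variational equation with $f=0$ has the solution $(H',g)$, whose norm lies between $\theta$ and $C/\nu$. The Wronskian of any two solutions is proportional to $e^\Phi$, which is nonincreasing on $[0,y_s]$. By reduction of order, the forward evolution operator is $O(\nu^{-K})$ on $[0,y_s+\nu]$. Likewise the backward one is $O(\nu^{-K})$ on $[y_s-\nu,Y]$. Hence all derivatives of the two half-orbits in $(y,c,M_0,\nu)$ are polynomially bounded. So are those of the implicit function, since $\mu\ge\theta\sqrt\nu$.

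Next take $(h,m,f)=\d_{M_0}(H,M,c)$. Then $J(0)=J(Y)=H'(0)$, which is negative and of order $1/\nu$. So \eqref{mel} gives
\[
\mu f=|H'(0)|\big(e^{-\Phi(Y)}-e^{-\Phi(0)}\big).
\]
Since $\nu\Phi(Y)\to S_+$ and $\nu\Phi(0)\to S_->S_+$, this proves (c). Also
\[
J(y)=e^{\Phi(y)}\Big(H'(0)e^{-\Phi(0)}-f\int_0^y2UTH'e^{-\Phi}\Big).
\]
Choose $\eta$ so that $2\nu\Phi<\min(S_+,S_--S_+)$ on $|y-y_s|\le\eta$. Then $J$ is exponentially small on this interval, and $|J|\le\nu^{-K}f$ on $[y_s-\eta,y_s+\nu]$.

Fixing the phase at the sonic point does not change $J$ and makes $h(y_s)=0$. The identity $(h/H')'=-J/(\nu sH'^2)$ then gives the bounds on $h$. The equation gives those on its $y$-derivatives. The remaining derivatives are exponentially small by interpolation with (b).
\end{proof}

\subsection{Viscous trains}\label{s:glue}

Given a train $p$, let $H_p(y)=H^\nu(y-y_j;s,Y_j)$ on $[y_j+\nu,y_{j+1}-\nu]$. On $|y-y_j|\le\nu$, interpolate between the two adjacent profiles with a fixed smooth cutoff in $(y-y_j)/\nu$. Set
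\[
c_p=\frac1N\sum_jc_j,\qquad W_p=(1/H_p,\ c_p-s/H_p).
\]
In the frame moving with speed $s$, the residual of $W_p$ in \eqref{sv} is
\[
\cR=(0,R),\qquad R=g(H_p,c_p)+\nu sH_p''-P(H_p)' .
\]
By Lemma~\ref{l:dep},
\be\label{res}
|\d_y^kR|\le\nu^{-K}\omega(p),\qquad \omega(p)+|\d_p(c_i-c_j)|+|\d_y^k\d_pR|\le e^{-\theta/\nu}.
\ee
Moreover $H_p$ satisfies on each cell the estimates and convergence statements of Proposition~\ref{p:prof}. Its sonic points are the $y_j$. We denote by $\bar y_j\in(y_j,y_{j+1})$ its shock centers.

\section{General spectral stability framework}\label{s:frame}

\subsection{The resolvent equation}

Let $L=L_p$ be the linearization of \eqref{sv} about $W_p=(T,U)$ in the moving frame. Writing $H=H_p$ and $V=(\tau,u)$,
\[
LV=\Big(s\tau'+u',\ \ su'+(s^2H^3\tau)'-U^2\tau-2UTu+\nu\big(H^2u'-2sHH'\tau\big)'\Big).
\]
It acts on $\cX=H^1\times L^2$ with domain $H^2\times H^2$. From now on, put
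\[
h=-H^2\tau,\qquad f=u+s\tau,\qquad m=(P'+\nu\lambda)h-\nu sh',\qquad n=2sf-m .
\]
Then $(\lambda-L)V=G$ is equivalent to the periodic system
\be\label{sys}
\begin{aligned}
f'&=-\lambda T^2h+r_1,\\
n'&=(\lambda+2UT)f-g_Hh+r_2,\\
\nu sh'&=(P'+\nu\lambda)h+n-2sf+r_3,
\end{aligned}
\ee
with $r_3=0$ and $\|r_1\|_{H^1}+\|r_2\|_{L^2}\le C\|G\|_\cX$. To check this, use
\[
H^2u'-2sHH'\tau=-(\lambda-s\d_y)h-H^2G_1,\qquad H^2g_H=U^2-2sUT,
\]
where $G_1$ is the first component of $G$. In particular $\lambda-L$ is invertible whenever it is injective. We write $Z=(f,n)$ and $\Theta(H)=(\lambda T,-g)$, so that the coefficient of $h$ in $Z'$ is $\Theta'(H)$.

\subsection{Inviscid trains}

Let $r_0=\min\{1,(F-2)/8\}$. For $\nu=0$ and $r_i=0$, system \eqref{sys} has a regular singular point at $H=1$, with exponents $0$ and $-2\lambda/(F-2)$. By \cite[Appendix~A]{JNRYZ}, for $\Re\lambda\ge-r_0$ its $H^1$ solutions form a line, analytic in $\lambda$. They are determined by their sonic values, which satisfy $(\lambda+2)f+2s\lambda h=0$.

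Let $(Z_0,h_0)$ be the solution with $h_0=1$ at the sonic point. We regard it as a function of $H$, the same for all rolls. The function $\phi=f_0/\lambda$ is analytic in $\lambda$. At $\lambda=0$,
\be\label{zero}
h_0=H'/v_s,\qquad Z_0=(0,-g/v_s),\qquad \phi=(T-T_*)/v_s .
\ee
Define $A(\lambda)$ and $B(\lambda)$ by $\lambda A=\det([\Theta],Z_0(H_+))$ and $\lambda B=\det([\Theta],Z_0(H_-))$. By \eqref{XY} and \eqref{zero},
\be\label{A0}
A(0)=B(0)=[g](X_Y-T_*)/v_s .
\ee

These functions give the determinant of \cite{JNRYZ}:
\be\label{Delta}
\Delta(\lambda,\xi)=\frac{F(F-2)}{2(F+1)}H_+H_-(\lambda+2)\,\lambda\,\big(A-e^{i\xi X}B\big).
\ee
Indeed, $h_E=h_0-\phi HH'$ and $q_E=c_0h_E+Hf_0$ solve the Eulerian eigenvalue equations for height and discharge. Subtract $c_0$ times the first row of $\Delta$ from the second. The columns become $(\lambda[H],-[Hg])$ and the Floquet jump of $(Hf_0,-n_0-\phi Hg)$. Their determinant is $H_+H_-\lambda(A-e^{i\xi X}B)$. The other factor converts the sonic value $h_E=(\lambda+2T_*)/(\lambda+2)$ to the normalization of \cite[\S4.3]{JNRYZ}.

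For an inviscid train, let $\alpha_j(Z_0,h_0)$ be the solution in the $j$th cell, and let $\eta_j$ measure the displacement of the $j$th shock. The linearized jump conditions are
\be\label{jump}
\alpha_jZ_0(H_+^j)-\alpha_{j+1}Z_0(H_-^j)-\eta_j[\Theta]_j=0,\qquad j=1,\dots,N .
\ee
They are recovered as a viscous limit in \S\ref{s:evans}.

\begin{proposition}\label{p:inv}
Up to sign, the determinant of \eqref{jump} is
\[
D(\lambda)=\lambda^N\Big(\prod_jA_j-\prod_jB_j\Big).
\]
If all rolls are stable, its only zero in $\Re\lambda\ge0$ is $\lambda=0$, of order $N+1$. Every stable roll satisfies $X_Y>c_0'$ and $X_s<0$.
\end{proposition}

\begin{proof}
Since $[g]\neq0$, we may eliminate $\eta_j$. This leaves the cyclic system $\lambda(A_j\alpha_j-B_j\alpha_{j+1})=0$, which gives $D$.

For a stable roll, \eqref{Delta} shows that $A(0)\ne0$, and that $|A|\ne|B|$ on the connected set $\{\Re\lambda\ge0\}\setminus\{0\}$. By \cite[\S6.2]{JNRYZ}, as $\lambda\to+\infty$ the function $\Delta$ is asymptotic, uniformly in $\xi$, to a positive function of $\lambda$ alone. So $A>0$ for large real $\lambda$, and $B/A\to0$. Hence $|B|<|A|$ on that whole set, and $A(0)>0$. Now \eqref{A0} and Lemma~\ref{l:signs} give the last assertion.

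Finally, $\prod_jB_j/A_j$ equals $1$ at the origin and has modulus less than $1$ elsewhere in $\Re\lambda\ge0$. By Hopf's lemma its derivative at the origin is nonzero.
\end{proof}

\subsection{The viscous spectral gap}

The next two sections prove the following.

\begin{proposition}\label{p:res}
Let $p$ range over a compact subset of $\cP$. There are $0<\theta<r$ and $K$ such that, for small $\nu$,
\[
\|(\lambda-L)^{-1}\|_{\cX\to\cX}\le\nu^{-K}\qquad\text{on }\ \{|\lambda|=r\}\cup\{|\lambda|\ge r,\ \Re\lambda\ge-\theta\}.
\]
The spectral projection $\Pi=\Pi_p$ associated with $|\lambda|<r$ has rank $N+1$.
\end{proposition}

Choose $r$ so small that, for all trains considered, the disc $|\lambda|\le r$ lies in $\Re\lambda>-r_0$ after scaling and contains no nonzero root of $D$. Suppose the resolvent bound fails. Then there is a sequence $\nu\to0$, with convergent trains, along which
\be\label{quasi}
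(\lambda-L)V=G,\qquad\|V\|_\cX=1,\qquad\|G\|_\cX=O(\nu^k)\ \text{ for every } k .
\ee
Here either $|\lambda|=r$, or $|\lambda|\ge r$ and $\liminf\Re\lambda\ge0$. We may assume that $\lambda$ and $\Lambda:=\nu\lambda$ converge on the Riemann sphere.

We shall renormalize $V$ in several ways. Each of the norms used controls $\nu^K\|V\|_\cX$ modulo $G$, so the forcing remains $O(\nu^k)$ for every $k$.

\section{Bounded frequencies}\label{s:low}

\subsection{Solutions in one cell}

We first record a formula valid whenever $\Lambda\to0$. Consider the interval around a shock center $\bar y$ that ends at a fixed distance from the adjacent sonic points. On it, the third equation of \eqref{sys} is exponentially stable in the direction away from $\bar y$, at a rate $\theta/\nu$. Therefore
\be\label{layer}
h=h(\bar y)\varphi+h^\flat,\qquad \varphi(y)=\exp\int_{\bar y}^y\frac{P'+\Lambda}{\nu s},\qquad|h^\flat|\le C\sup(|Z|+|r_3|).
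\ee
Here $|\varphi|\le Ce^{-\theta d/\nu}$, and $\varphi(\bar y+\nu\zeta)\to\bar H'(\zeta)/\bar H'(0)$.

We call the forcing \emph{negligible} if $\|r_1\|_{H^1}+\|r_2\|_{L^2}=O(\nu^k)$ for every $k$, and $r_3$ is a bounded constant times $\nu H'$. On a cell $[\bar y_-,\bar y_+]$ with sonic point $y_s$, we define the \emph{data} of a solution by
\[
\alpha=h(y_s),\qquad\eta_\pm=h(\bar y_\pm)/H'(\bar y_\pm).
\]
We write $H_-$ and $H_+$ for the limiting heights just inside the left and right ends of the cell.

\begin{lemma}\label{l:cell}
Let $\nu\to0$, let $\lambda$ converge in $\Re\lambda\ge-r_0$, and let the forcing be negligible. If the data converge, then $Z$ and $\nu h$ are bounded. With limits on the right-hand sides,
\begin{align}
Z(\bar y_\pm)&\to\alpha Z_0(H_\pm)-\eta_\pm\big(\Theta(H_\pm)-\Theta(1)\big),\label{ends}\\
\int T^2h\,dy&\to\alpha\int T^2h_0\,dy+\eta_-(1-T_-)+\eta_+(T_+-1).\label{mass}
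\end{align}
For zero forcing and small $\nu$, the data parametrize the solution space.
\end{lemma}

\begin{proof}
Fix a small neighborhood $I$ of $y_s$, and put
\[
\mathcal N=\sup|Z|+\sup_I|h|+|\eta_-|+|\eta_+| .
\]
Assume first that $\mathcal N$ is bounded. Eliminating $n$ from \eqref{sys} gives
\[
-\nu sh''+(P'+\Lambda)h'+\big(2sT^2\lambda+P''H'-g_H\big)h=-(\lambda+2UT)f+2sr_1-r_2-r_3' .
\]
At the sonic point, $P''H'$ and $g_H$ both tend to $(F-2)/F$. After division by $2sT^2$, Lemma~\ref{l:sonic} of the appendix applies. It bounds $h$ in $H^1$ near $y_s$.

Away from $y_s$ we use \eqref{layer}. The function $Z$, minus the integrals of $\Theta'(H)h(\bar y_\pm)\varphi$, is equicontinuous. Along a subsequence, $Z$ then converges locally uniformly in the open cell. By Duhamel's formula, $h^\flat$ converges locally uniformly to $(2sf-n)/P'$. The limit is an $H^1$ solution of the inviscid system, so it equals $\alpha(Z_0,h_0)$.

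For continuous $k$, the layer term satisfies
\[
\int k(H)h(\bar y_-)\varphi\,dy\to\eta_-\int_0^\infty k(\bar H)\bar H'\,d\zeta=\eta_-\int_1^{H_-}k(H)\,dH ,
\]
and similarly at $\bar y_+$. This gives \eqref{ends} and \eqref{mass}. It also shows that $\mathcal N\to0$ if the data tend to zero.

If $\mathcal N$ were unbounded, dividing by $\mathcal N$ would contradict this last fact. For the same reason, a homogeneous solution with zero data vanishes.
\end{proof}

\subsection{The Evans function}\label{s:evans}

By Lemma~\ref{l:cell}, periodic homogeneous solutions correspond to vectors $(\alpha_j,\eta_j)_{j\le N}$ for which $Z$ is continuous at every $\bar y_j$. This is a $2N\times2N$ linear system, analytic in $\lambda$. By \eqref{ends} it converges locally uniformly to \eqref{jump}.

Its determinant is a nonvanishing analytic multiple of the periodic Evans function of \eqref{sys}. So its zeros are the eigenvalues of $L$, counted with algebraic multiplicity \cite{G}. By Hurwitz's theorem and Proposition~\ref{p:inv}, exactly $N+1$ of them lie in $|\lambda|<r$.

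Now suppose that $\lambda$ is bounded in \eqref{quasi}. Normalize $V$ by the sum of the norms $\mathcal N$ over all cells. By Lemma~\ref{l:cell} and its proof, a subsequence of the data converges to a nonzero solution of \eqref{jump}. This is impossible, since $D\ne0$ at the limit of $\lambda$.

\subsection{Derivatives of mass and length}\label{s:C1}

We complete the proof of Lemma~\ref{l:dep}. Take a periodic wave from Proposition~\ref{p:prof}, and let $\d$ stand for $\d_{M_0}$ or $\nu\d_\nu$. Then $(f,m,h)=\d(c,M,H)$ solves \eqref{sys} on $[0,Y]$ with $\lambda=0$. The only forcing is $r_3=0$ or $r_3=-\nu sH'$, respectively. Periodicity gives
\[
\eta_-=0,\qquad\eta_+=-\d Y,\qquad m(0)=\d M_0,\qquad m(Y)=\d M_0+\eta_+g(1,c),
\]
and $g(1,c)\to0$. By \eqref{zero} and \eqref{ends}, limiting data satisfy
\[
\alpha g_-/v_s=\d M_0,\qquad \alpha g_+/v_s-\eta_+g_+=\d M_0 .
\]
This system is nonsingular. So the data are bounded, since otherwise we could divide by their size, and they converge. We find $\d Y\to(1/g_+-1/g_-)\,\d M_0$. By \eqref{mass},
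\[
\d X=\d Y-\int T^2h\ \to\ (T_+/g_+-T_-/g_-)\,\d M_0 .
\]
These are the required limits.

\section{High-frequency analysis}\label{s:high}

We now exclude \eqref{quasi} when $|\lambda|\to\infty$.

\subsection{The case $|\Lambda|\to\infty$}\label{s:vhigh}

Use the variable $\zeta=y/\nu$, in which the derivatives of $H$ are bounded. Let $w=u+\d_\zeta h$ be the effective velocity. Up to terms controlled by $G$ in $\cX$, the equations give
\be\label{eff}
\begin{gathered}
(\Lambda-s\d_\zeta)\tau=\d_\zeta u,\qquad(\Lambda-s\d_\zeta+s^2H)w=O(|V|),\\
(\Lambda-s\d_\zeta)u-\d_\zeta(H^2\d_\zeta u)=O(|V|+|\d_\zeta\tau|).
\end{gathered}
\ee
Let $E=\|V\|_{L^2}+\|G\|_{H^1\times L^2}$, with norms in $\zeta$. Testing the second equation with $\bar w$ gives $\|\d_\zeta\tau\|\le CE$. Testing the third with $\bar u$ gives $\|\d_\zeta u\|\le CE$, and then $|\Lambda|\|u\|^2\le CE^2$. The first gives $|\Lambda|\|\tau\|\le CE$. For large $|\Lambda|$, therefore, $V$ is controlled by $G$. This contradicts \eqref{quasi}.

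The same tests bound the growth of $\|\tau\|^2+\|u\|^2+\|w\|^2$ in the time-dependent problem. By the Lumer--Phillips theorem, $L$ generates a semigroup with
\be\label{crude}
\|e^{tL}\|_{\cX\to\cX}\le\nu^{-K}e^{Ct/\nu}.
\ee

\subsection{The case of a finite nonzero limit of $\Lambda$}

Normalize $\sup(|Z|+|h|)=1$ and rescale by $\nu$ around a maximum point. In the limit we obtain a nonzero bounded solution of
\[
f'=-\Lambda T^2h,\qquad n'=\Lambda f,\qquad sh'=(P'+\Lambda)h+n-2sf ,
\]
with $\Re\Lambda\ge0$ and $\Lambda\ne0$. Here $H$ is either a constant or a translate of $\bar H$.

For constant $H$, a mode $e^{i\xi\zeta}$ with $\xi$ real requires
\be\label{disp}
(\Lambda-is\xi)^2+H^2\xi^2(\Lambda-is\xi)+s^2H^3\xi^2=0 .
\ee
This forces $\Re\Lambda<0$ or $\Lambda=0$. So $H$ is not constant, and the solution decays exponentially at both ends.

We finish with the effective-velocity energy estimate for large viscous shocks; cf.\ \cite{MW,VY}. The functions $\phi=f/\Lambda$ and $\psi=n/\Lambda-s\phi+h$ satisfy
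\[
(\Lambda-s\d)\phi-\psi'=(H^2\phi')',\qquad(\Lambda-s\d)\psi=s^2H^3\phi' .
\]
Testing with $\bar\phi$ and $\bar\psi/(s^2H^3)$ gives
\[
\Re\Lambda\int\Big(|\phi|^2+\frac{|\psi|^2}{s^2H^3}\Big)+\int H^2|\phi'|^2+\frac1{2s}\int(H^{-3})'|\psi|^2=0 .
\]
Since $\bar H$ decreases, the solution vanishes. This is a contradiction.

\subsection{The case $\Lambda\to0$}

Write \eqref{sys} as $\bY'=(\lambda\mathbb A+\mathbb B)\bY+(r_1,r_2,0)$ for $\bY=(f,n,h)$. The only nonzero row of $\mathbb B$ is the second, $(2UT,0,-g_H)$. The eigenvalues of $\mathbb A(H,\Lambda)$ are the roots of
\[
Q(k)=(P'+\Lambda-\Lambda sk)H^2k^2+2sk-1 .
\]
Put $w=H^{3/2}$ in this subsection. For $H$ away from $1$ the roots are
\[
k_1=\frac1{s(1+w)}+O(\Lambda),\qquad k_2=\frac1{s(1-w)}+O(\Lambda),\qquad k_3=\frac{P'}{s\Lambda}+O(1).
\]
The eigenvectors are $e_i=(k_i,1,-H^2k_i^2)$ for $i=1,2$, and $e_3=(0,0,1)+O(\Lambda)$. They and their dual basis $l_i$ are smooth in $(H,\Lambda)$ up to $\Lambda=0$. The quantities $k_1$, $e_1$ and
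\[
l_1=\frac{(1/k_1-2s,\ 1,\ \Lambda sk_1)}{2-2sk_1-\Lambda sH^2k_1^3}
\]
are also smooth at $H=1$.

By \eqref{disp}, $\Re(\Lambda k_i)\ne0$ when $\Re\Lambda\ge0$ and $\Lambda\ne0$. So the signs of these real parts are those found for small real $\Lambda>0$. Since $\lambda k_1$ and $\lambda k_2$ are Lipschitz in $\lambda$ and $\liminf\Re\lambda\ge0$, we get
\be\label{sign}
\Re(\lambda k_1)\ge-o(1),\qquad(1-w)\Re(\lambda k_2)\ge-o(1).
\ee
Let $z_i=l_i\bY$. Normalize $\sup|Z|+\sup_I|h|=1$, where $I$ is a fixed small neighborhood of the sonic points. We show in four steps that this quantity tends to zero.

\medskip
\noindent\emph{Step 1: the shock layers.} Integrate the equation for $f$ over $[\bar y,\bar y+\nu]$ and use \eqref{layer}. This gives $|\Lambda h(\bar y)|\le C$. Set $d_\nu=\nu|\Lambda|^{-1/2}$, so that $d_\nu/\nu\to\infty$ and $|\lambda|d_\nu\to0$.

Then $\bY$ is bounded on $\{d\ge d_\nu/2\}$. By \eqref{slope}, $H'-v_0(H)\to0$ in $L^1$ on this set. On $\{d\le d_\nu\}$, the oscillation of $n$ is
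\[
O\big(|\lambda|d_\nu+\nu|h(\bar y)|\big)+o(1)=o(1),
\]
and that of $f$ is $O(|\Lambda h(\bar y)|)+o(1)$. Moreover
\be\label{fjump}
f(\bar y+d_\nu)-f(\bar y-d_\nu)=-\Lambda h(\bar y)\int_\R\frac{\bar H^{-2}\bar H'}{\bar H'(0)}\,d\zeta+o(1),
\ee
and the integral is positive.

\medskip
\noindent\emph{Step 2: the sonic points.} On $I$, for a function $\chi(y)$ to be chosen, set
\[
\tilde k=k_1+\chi/\lambda,\qquad\rho=H^2\tilde k,\qquad\beta=(P'+\Lambda-\Lambda s\tilde k)\rho-\nu s\rho' .
\]
Up to the forcing, $\tilde h=h+\rho f$ and $\tilde m=m+\beta f$ satisfy
\be\label{ric}
\nu s\tilde h'=(P'+\Lambda-\Lambda s\tilde k)\tilde h-\tilde m,\qquad \tilde m'=\big(g_H-\lambda T^2(2s+\beta)\big)\tilde h+ef ,
\ee
where
\[
e=\beta'-2UT-g_H\rho+\lambda Q(\tilde k)-\Lambda s\tilde k\rho' .
\]
Let $\beta_0=(P'+\Lambda-\Lambda sk_1)H^2k_1=1/k_1-2s$. In $C^1$ we have
\[
e=Q'(k_1)\chi+\beta_0'-2UT-g_HH^2k_1-\Lambda sk_1(H^2k_1)'+O(1/\lambda).
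\]
The root $k_1$ is simple, so we can choose $\chi$, bounded in $C^3$, to make $e=O(1/\lambda)$ in $C^1$. Then $ef$ is bounded in $H^1$.

Also $\lambda(\beta-\beta_0)=P'H^2\chi+O(\Lambda)$ in $C^1$, and this tends to zero at the sonic point. Eliminate $\tilde m$ from \eqref{ric} and divide by $T^2/k_1$. The resulting equation for $\tilde h$ satisfies the hypotheses of Lemma~\ref{l:sonic}. On a smaller fixed neighborhood, therefore,
\[
\|\tilde h'\|_{L^2}+\sqrt\nu\,\|\tilde h''\|_{L^2}+|\lambda|\|\tilde h\|_{L^2}\le C .
\]
So $\tilde h$, $\nu\tilde h'$ and $\tilde m$ tend to zero uniformly there. This means that
\be\label{pol}
\bY=z_1e_1+o(1).
\ee

\medskip
\noindent\emph{Step 3: the rest of the cell.} Between that neighborhood and $\{d=d_\nu/2\}$,
\[
z_i'=\lambda k_iz_i+\sum_jC_{ij}z_j+o(1)_{L^1},\qquad C_{ij}=(l_i\mathbb B+v_0\d_Hl_i)e_j .
\]
The mode $z_3$ decays at a rate $\theta/\nu$ away from the shock. So $z_3\to0$ uniformly on $\{d\ge d_\nu\}$. On that set the function
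\[
\tilde z_2=z_2-\frac{C_{21}z_1}{\lambda(k_1-k_2)}
\]
satisfies $\tilde z_2'=(\lambda k_2+O(1))\tilde z_2+o(1)_{L^1}$. By Step 2 it is $o(1)$ at the sonic end. By \eqref{sign} we may apply Gronwall's lemma moving away from the sonic point. Thus \eqref{pol} holds uniformly on $\{d\ge d_\nu\}$.

\medskip
\noindent\emph{Step 4: the transmitted wave.} On $\{d\ge d_\nu\}$ we now have
\[
z_1'=(\lambda k_1+\gamma)z_1+o(1)_{L^1},
\]
where $\gamma$ is $l_1\mathbb Be_1-v_0\,l_1\d_He_1$ evaluated at $\Lambda=0$, $c=c_0$. Explicitly,
\[
(1+w)\gamma=\frac{UT}{s}+\frac{U^2}{2s^2w}+\frac34v_0T(w-1).
\]
This is clearly positive for $H\ge1$. For $H<1$ the second term equals $\frac12(F+1-T)^2T^{3/2}$. The third is at least $-\frac14(F+1-T)^2T$, because $v_0\le(F+1-T)^2/3$. So \emph{$\gamma>0$ everywhere}.

By \eqref{sign} there is $q<1$ such that
\[
|z_1(\bar y_{j-1}+d_\nu)|\le q\,|z_1(\bar y_j-d_\nu)|+o(1).
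\]
By \eqref{pol}, $z_1=n+o(1)$ at these points. By Step 1, $n$ changes by $o(1)$ across each layer. Going once around the torus, we find that $z_1\to0$ at these points.

Integrating leftward in each cell, $z_1\to0$ and hence $\bY\to0$ uniformly on $\{d\ge d_\nu\}$. By \eqref{fjump}, $\Lambda h(\bar y)\to0$. So $Z\to0$ in the layers as well. This contradicts the normalization and proves Proposition~\ref{p:res}.

\section{Nonlinear dynamics}\label{s:nonlin}

\subsection{Almost conserved quantities}

For a tangent vector $\dot p$, write $\dot q=(\dot s,\dot Y_1,\dots,\dot Y_N)$ and
\[
\Xi_j(\dot q)=X_s\dot s+(X_Y-c_0')\dot Y_j ,
\]
with coefficients evaluated at $(s,Y_j)$. By Proposition~\ref{p:inv}, $\sum_jX_s/(X_Y-c_0')<0$. Since $\sum_j\dot Y_j=0$, it follows that
\be\label{inv}
|\dot q|\le C\max_j|\Xi_j(\dot q)| .
\ee

\begin{lemma}\label{l:ell}
There are linear functionals $\ell_j$ on $\cX$, of norm at most $\nu^{-K}$, such that
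\begin{align}
|\ell_j(LV)|&\le e^{-\theta/\nu}\|V\|_\cX,\label{l1}\\
\ell_j(\cR)&=c_{j+1}-c_j+O(e^{-\theta/\nu}\omega),\label{l2}\\
\ell_j(\d_pW_p\,\dot p)&=\Xi_j(\dot q)+o(1)|\dot q|+O(e^{-\theta/\nu})|\dot p| .\label{l3}
\end{align}
\end{lemma}

\begin{proof}
Normalize $H_s=1$ at $p$. Let $\mathcal Lh=(P'h-\nu sh')'-g_Hh$. The operator $V\mapsto LV$ sends $\tau$ to $f'$, and it sends $u-s\tau+\nu h'$ to $-\mathcal Lh-2UTf$.

On an exact profile, $\mathcal L^*(H'e^{-\Phi})=0$, because $\nu s(H'e^{-\Phi})'=-ge^{-\Phi}$. Take this function for the profile $H_k:=H^\nu(\cdot-y_k;s,Y_k)$, with $\Phi(y_k)=0$. Cut it off in $\eta/2\le|y-y_k|\le\eta$, and normalize the result $\varrho_k$ by $\int2UT\varrho_k=1$. On its support, Lemma~\ref{l:dep}(d) gives $H_p-H_k=O(\nu^{-K}\omega)$, with $y$-derivatives. Hence $\mathcal L^*\varrho_k=O(e^{-\theta/\nu})$. Moreover $\varrho_k$ concentrates at $y_k$, with mass tending to $1/2$.

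Working in a local coordinate near $y_k$, define
\[
\tilde\ell_k(V)=\int\Big(\int_{-\infty}^y2UT\varrho_k-1_{y>y_k}\Big)\tau\,dy-\int\varrho_k\,(u-s\tau+\nu h')\,dy ,
\]
and set
\[
\ell_j(V)=\int_{y_j}^{y_{j+1}}\tau\,dy+\tilde\ell_j(V)-\tilde\ell_{j+1}(V).
\]
Integration by parts gives $\tilde\ell_k(LV)=f(y_k)+\int h\,\mathcal L^*\varrho_k$. This proves \eqref{l1}.

On the support of $\varrho_k$,
\[
R=2UT(c_k-c_p)-\mathcal L(H_p-H_k)+O(\nu^{-K}\omega^2).
\]
So $\tilde\ell_k(\cR)=c_p-c_k+O(e^{-\theta/\nu}\omega)$, which proves \eqref{l2}.

For \eqref{l3} we neglect terms $O(e^{-\theta/\nu})|\dot p|$. Since $T=1$ at $y_j$ and $y_{j+1}$, the first integral in $\ell_j$ equals $dX_\nu(\dot s,\dot Y_j)-\dot Y_j$. By Lemma~\ref{l:dep}(d), near $y_k$ the function $W_p$ depends only on $s$ and $y-y_k$, in the same way for every $k$. So
\[
\tilde\ell_k(\d_pW_p\,\dot p)=a\dot y_k+a'\dot s ,
\]
with $a$ and $a'$ independent of $k$. Here
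\[
a=\tilde\ell_k(-W_p')=o(1)-\int\varrho_k(2sT'-\nu H'')\to sv_s .
\]
Thus the left side of \eqref{l3} is $dX_\nu(\dot s,\dot Y_j)-(1+a)\dot Y_j$. We conclude by Lemma~\ref{l:dep}(a) and $1+sv_s=c_0'$.
\end{proof}

\subsection{Linear estimates}

By Proposition~\ref{p:res} and the maximum principle, the resolvent of $L$ on $\ker\Pi$ is $O(\nu^{-K})$ throughout $\Re\lambda\ge-\theta$.

We use the quantitative Gearhart--Pr\"uss theorem of Helffer and Sj\"ostrand \cite{HS}. For a semigroup on a Hilbert space, suppose the resolvent is bounded by $C_1$ on $\Re\lambda\ge-\theta$ and the semigroup is bounded by $C_2$ on $[0,\nu]$. Then the semigroup is bounded by $C\,C_1C_2^2\,\nu^{-1}e^{-\theta t}$ for $t\ge2\nu$. With \eqref{crude} this gives
\be\label{decay}
\|e^{tL}(1-\Pi)\|_{\cX\to\cX}\le\nu^{-K}e^{-\theta t}.
\ee
Writing $V=LL^{-1}V$ on $\ker\Pi$ and using \eqref{l1}, we also get
\be\label{ellker}
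|\ell_j(V)|\le e^{-\theta/\nu}\|V\|_\cX\qquad\text{if }\Pi V=0 .
\ee

Next we identify the range of $\Pi$. Differentiating the definition of $\cR$ gives
\[
L\,\d_pW_p\,\dot p=-\dot s\,W_p'+\d_p\cR\,\dot p,\qquad LW_p'=\cR' .
\]
By \eqref{res}, $L^2\d_pW_p$ is exponentially small. Hence so is $(1-\Pi)\d_pW_p$.

On the other hand, $\|\d_pW_p\,\dot p\|_\cX\ge\nu^K|\dot p|$. Indeed, \eqref{l3} and \eqref{inv} control $\dot q$, and the remaining direction is the translation $W_p'$. Since $\Pi$ has rank $N+1$, the map $\Pi\d_pW_p$ is an isomorphism onto the range of $\Pi$, with inverse $O(\nu^{-K})$. It follows that $L^2\Pi$ is exponentially small. By Taylor's formula and \eqref{decay},
\be\label{poly}
\|e^{tL}\|_{\cX\to\cX}\le\nu^{-K}\qquad\text{for }0\le t\le1/\nu .
\ee

By Lemma~\ref{l:dep}(b) and the resolvent identity, the derivatives of $W_p$ and $\Pi_p$ in $p$ are polynomially bounded. Apply the contraction principle to the equation $\Pi_p\Pi_{\tilde p}(W-W_{\tilde p})=0$. We find that if $\|W-W_p\|_{H^1}$ is below a sufficiently high power of $\nu$, there is a train $\tilde p$ with
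\be\label{mod}
\Pi_{\tilde p}(W-W_{\tilde p})=0,\qquad|\tilde p-p|+\|W-W_{\tilde p}\|_{H^1}\le\nu^{-K}\|W-W_p\|_{H^1}.
\ee

\subsection{Proof of Theorem~\ref{t:law}}

We advance by steps of length $t_*$, with $2\le t_*\le1/\nu$ to be chosen. All estimates are taken on a compact neighborhood of $\cK'$. Until $t_*$ is fixed, the constants do not depend on it.

Suppose that at time $t_n=nt_*$ we have $W=W_{p_n}+V_n$ with $\Pi_{p_n}V_n=0$. Suppose also that $b_n:=\omega(p_n)+\|V_n\|_{H^1}$ is below a sufficiently high power of $\nu$. For $n=0$ this is provided by \eqref{mod}.

\medskip
\noindent\emph{One step.} Freeze $p=p_n$, pass to the frame of speed $s$, and restart time at $0$. The perturbation solves
\[
V_t=LV+\cR+(0,\mathcal Q(V)),\qquad V(0)=V_n .
\]
Set $|||V|||=\sup_{[0,t_*]}\|V\|_{H^1}+\|u\|_{L^2(0,t_*;H^2)}$. The worst terms in $\mathcal Q$ are of the types $\tau u''$ and $\tau'u'$. So for small arguments
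\[
\|\mathcal Q(V)-\mathcal Q(\tilde V)\|_{L^2L^2}\le\nu^{-K}\big(|||V|||+|||\tilde V|||\big)\,|||V-\tilde V||| .
\]
For the linear problem $V_t=LV+(0,k)$, Duhamel's formula and \eqref{poly} bound $\sup\|V\|_\cX$. Testing the second equation with $-u''$ gives
\be\label{smooth}
\frac d{dt}\|u'\|_{L^2}^2+\theta\nu\|u''\|_{L^2}^2\le\nu^{-K}\big(\|V\|_\cX^2+\|k\|_{L^2}^2\big).
\ee
Hence $|||V|||\le\nu^{-K}(\|V(0)\|_{H^1}+\|k\|_{L^2L^2})$. By contraction, the nonlinear solution exists on $[0,t_*]$ and satisfies $|||V|||\le\nu^{-K}b_n$.

Now use Duhamel's formula with \eqref{decay}, and then the smoothing in \eqref{smooth} on $[t_*-1,t_*]$. This yields
\[
\|V(t_*)\|_{H^1}\le\nu^{-K}\big(\omega(p_n)+e^{-\theta t_*}\|V_n\|_{H^1}+b_n^2\big).
\]
Apply \eqref{mod} to write $W_p+V(t_*)=W_{\tilde p}+\tilde V$. Let $p_{n+1}$ and $V_{n+1}$ be $\tilde p$ and $\tilde V$ translated by $st_*$. Then $|\tilde p-p|$ and $\|V_{n+1}\|_{H^1}$ obey the same bound as $V(t_*)$.

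\medskip
\noindent\emph{Iteration.} By \eqref{res}, $|\omega(p_{n+1})-\omega(p_n)|\le e^{-\theta/\nu}b_n$. Fix $t_*=K_1|\log\nu|$, with $K_1$ so large that $\nu^{-K}e^{-\theta t_*}\le\frac14e^{-\theta t_*/2}$. Then take $K_0$ large. By induction,
\be\label{ind}
\|V_n\|_{H^1}\le2\nu^{-K}\omega(p_n)+e^{-\theta t_n/2}\|V_0\|_{H^1}.
\ee
In particular $b_n$ remains small, and the construction continues as long as $p_n\in\cK'$.

\medskip
\noindent\emph{The law of motion.} Apply $\ell_j$, frozen at $p$, to the equation for $V$ and integrate over $[0,t_*]$. By \eqref{l1}, \eqref{l2} and \eqref{ellker},
\[
\ell_j(V(t_*))=t_*(c_{j+1}-c_j)+O(\eps_n),\qquad\eps_n:=\nu^{-K}\big(e^{-\theta/\nu}+b_n\big)b_n .
\]
Since $\Pi_p\tilde V=(\Pi_p-\Pi_{\tilde p})\tilde V$ is quadratically small, \eqref{ellker} gives $\ell_j(\tilde V)=O(\eps_n)$. Also
\[
W_{\tilde p}-W_p=\d_pW_p(\tilde p-p)+O(\eps_n).
\]
Let $\dot q$ be the increment of $(s,Y_1,\dots,Y_N)$ divided by $t_*$. By \eqref{l3},
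\[
\Xi_j(\dot q)=c_{j+1}-c_j+o(1)|\dot q|+O(\eps_n).
\]
Define $p(t)$ by linear interpolation of the $p_n$. For $K_0$ large, \eqref{ind} shows that $\eps_n=o(1)b(t)$ on $[t_n,t_{n+1}]$, after decreasing $\theta$. Over one step the coefficients of $\Xi_j$ change by $o(1)$. By \eqref{res}, the differences $c_{j+1}-c_j$ change by $o(1)b(t)$.

Now \eqref{inv} gives $|\dot q|\le Cb$, and \eqref{law} follows. The first bound in \eqref{close} follows from $|||V|||+|\tilde p-p|\le\nu^{-K}b_n$ and \eqref{ind}. \qed

\subsection{Proof of Theorem~\ref{t:eq} and Corollary~\ref{c:eq}}

Apply Theorem~\ref{t:law} with a compact neighborhood $\cK'$ of $\cK$. By \eqref{law} and \eqref{RI},
\be\label{upwind}
\dot\cI_j=\kappa_j(c_{j+1}-c_j)+o(1)b,\qquad\theta\le\kappa_j\le C .
\ee
Both $\cI$ and $c_\nu$ increase with $Y$. So the $\cI_j$ and the $c_j$ are ordered in the same way. Let $\pi$ be a permutation that puts them in increasing order.

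\medskip
\noindent\emph{A Lyapunov function.} Set $E=\sum_{k=1}^N\Gamma^k\cI_{\pi(k)}$. Choose the constant $\Gamma$ so large that the numbers $\beta_k=\Gamma^k\kappa_{\pi(k)}$ always satisfy $\beta_{k+1}-\beta_k\ge1$. For $k<N$, let
\[
Q_k=\sum_{i\le k}\big(c_{\pi(i)+1}-c_{\pi(i)}\big).
\]
The set $\{\pi(1),\dots,\pi(k)\}$ is a union of arcs of $\Z/N\Z$. On each arc the sum telescopes to a value of $c$ outside the set minus one inside it. Hence $Q_k\ge c_{\pi(k+1)}-c_{\pi(k)}\ge0$. Summation by parts gives, for almost every $t$,
\be\label{lyap}
\dot E=-\sum_{k<N}(\beta_{k+1}-\beta_k)Q_k+o(1)b\le-\omega+o(1)b .
\ee
Since $E$ is bounded on $\cK'$, we get $\int b\,dt\le C$, uniformly in $\nu$ and in the time interval.

\medskip
\noindent\emph{Proof of (i).} By \eqref{upwind}, $\max_j\cI_j$ can increase, and $\min_j\cI_j$ can decrease, by at most $o(1)\int b=o(1)$. Summing \eqref{law} shows that $\sum_jX_j$ changes by $o(1)$. By compactness of $\cK'$, the train stays within $o(1)$ of $\cK$. It therefore never leaves $\cK'$, and the solution is global.

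\medskip
\noindent\emph{Proof of (ii).} By \eqref{close}, $(s,Y_1,\dots,Y_N)$ has finite total variation and converges. Since $\omega$ is integrable, it vanishes at the limit. By \eqref{cY}, all the limiting $Y_j$ equal $\cY/N$.

For the rate, let $\mathcal G(t)=\int_t^\infty b$. The common limit of the $\cI_j$ lies within $o(1)\mathcal G(t)$ of the interval spanned by the $\cI_j(t)$. By \eqref{cY}, this interval has length at most $e^{C/\nu}\omega(p(t))$. Integrating \eqref{lyap} from $t$ to $\infty$ then gives
\[
\mathcal G(t)\le e^{C/\nu}b(t)=-e^{C/\nu}\dot{\mathcal G}(t).
\]
So $\mathcal G$ decays at the rate $e^{-C/\nu}$. By \eqref{close}, so do $s-s_\infty$, $Y_j-\cY/N$ and $b$. Moreover $y_j-s_\infty t$ converges at the same rate. When all $Y_j$ are equal, $W_p$ is an exact traveling wave. So (ii) follows from \eqref{close}.

\medskip
\noindent\emph{Proof of (iii).} The function $S$ increases with $Y$. For small $\eps$ and $t\le t_\eps$, \eqref{cY} therefore gives
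\[
\nu\log\omega(p(t))=-\min_jS(s^0,Y_j^0)+O(\eps)+o(1).
\]
The upper bound on $t_\eps$ follows from $\int\omega\le C$. The lower bound follows from $\eps\le C\int_0^{t_\eps}\omega+o(1)$.

\medskip
\noindent\emph{Proof of the corollary.} Replace $\cU$ by a small box about $(s_*,Y_*)$ in the coordinates $(s,\cI)$. There
\[
\d_sY|_{\cI}=-X_s/(X_Y-c_0')\ge\theta .
\]
If all $\cI_j$ are within $O(\eps)$ of $\cI(s_*,Y_*)$, the constraint $\sum_jY_j=NY_*$ forces $|s-s_*|=O(\eps)$. For small $\eps$ the set $\cK$ thus stays away from the boundary of the box, and so it is compact. \qed

\appendix

\section{A local estimate at sonic points}\label{s:app}

\begin{lemma}\label{l:sonic}
Consider a sequence with $\nu\to0$, $\Lambda=\nu\lambda\to0$ and $\liminf\Re\lambda\ge-(F-2)/8$. On a fixed interval about $0$, let
\[
-\nu a_2\psi''+a_1\psi'+(\lambda+a_0)\psi=G_1+G_2 .
\]
Assume the following.
\begin{enumerate}
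\item[(a)] For $i=1,2$, $a_i=a_i^0+O(\Lambda)$ in $C^1$, where $a_i^0$ is real and bounded in $C^2$.
\item[(b)] $a_2^0\ge\theta$, $a_1^0(0)=0$, and $(a_1^0)'(0)\to(F-2)/2$.
\item[(c)] $a_0$ is bounded in $C^1$, and $a_0(0)\to0$.
\item[(d)] $\|G_1\|_{H^1}+\nu^{-1/2}\|G_2\|_{L^2}+\|\psi\|_{L^\infty}+\nu\|\psi'\|_{L^\infty}\le C$.
\end{enumerate}
Then, on a smaller fixed interval about $0$,
\[
\|\psi'\|_{L^2}+\sqrt\nu\,\|\psi''\|_{L^2}+|\lambda|\,\|\psi\|_{L^2}\le C .
\]
\end{lemma}

\begin{proof}
The derivative $v=\psi'$ solves
\[
-\nu(a_2v')'+(a_1v)'+(\lambda+a_0)v=G_1'-a_0'\psi+G_2' .
\]
Let $\chi$ be an even cutoff, nonincreasing in $|y|$ and supported in $|y|\le\eta$. Let $\vartheta=1-\Gamma\Lambda$, where $\Gamma$ is a constant with $\Gamma\eta\le1$. Multiply the equation by $\vartheta\chi^2\bar v$, integrate, and take real parts. We estimate the terms for large indices in the sequence.

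The second-order term is at least $\theta\nu\|\chi v'\|^2-C\nu\|\chi'v\|^2$. The real part $a_1^0$ of the transport coefficient contributes
\[
\int\Big(\tfrac12(a_1^0)'\chi^2-a_1^0\chi\chi'\Big)|v|^2\ge\Big(\frac{F-2}4-C\eta-o(1)\Big)\|\chi v\|^2 ,
\]
because $a_1^0\chi'\le0$.

On the support of $\chi$ we have $|\vartheta a_1-a_1^0|\le C_0|\Lambda|$, with $C_0$ independent of $\Gamma$. The derivative of this difference is $o(1)$. So the rest of the transport term is bounded by
\[
\frac\theta4\nu\|\chi v'\|^2+\Big(\frac{C_0^2}{\theta}\nu|\lambda|^2+o(1)\Big)\|\chi v\|^2 .
\]
The possibly large term $\nu|\lambda|^2$ is compensated by the multiplier $\vartheta$, since
\[
\Re(\vartheta\lambda)=(1-2\Gamma\Re\Lambda)\Re\lambda+\Gamma\nu|\lambda|^2\ge-\frac{F-2}8-o(1)+\Gamma\nu|\lambda|^2 .
\]
Take $\Gamma=C_0^2/\theta$, and then $\eta$ small. The term $a_0$ is $O(\eta)+o(1)$ and is absorbed. After integrating $G_2'$ by parts, we obtain
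\[
\|\chi v\|^2+\nu\|\chi v'\|^2\le C+C\nu\|\chi'v\|^2 .
\]
Since $v=O(1/\nu)$, a first application gives $\|v\|^2\le C/\nu$ on $|y|\le\eta/2$. A second application, with $\chi$ supported in that interval, bounds $\|v\|^2+\nu\|v'\|^2$ on $|y|\le\eta/4$. The original equation then bounds $|\lambda|\|\psi\|$ there.
\end{proof}

\end{document}
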